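\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\coker}{\operatorname{coker}}

\title{Exotically knotted algebraic curves in $\cc^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct two nonsingular algebraic curves in $\cc^2$ that are isotopic through homeomorphisms but are not related by any diffeomorphism of $\cc^2$. This refutes Hayden's expectation that algebraic curves are never exotically knotted. The curves are rational of degree 14 and come from a single subgroup of the modular group. They are distinguished by the sign of a Seiberg--Witten invariant, using an argument that needs no control of the diffeomorphism at infinity.
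\end{abstract}

\maketitle

\section{Introduction}

Two smooth surfaces in a 4-manifold are \emph{exotically knotted} when one can be moved to the other by ambient homeomorphisms, but not by ambient diffeomorphisms. Hayden \cite{H1} found exotically knotted complex curves in the 4-ball and asked whether they exist in $\cc^2$. He answered this in \cite{H2} by a transcendental construction using Fatou--Bieberbach domains.

For \emph{algebraic} curves the evidence pointed the other way. Neumann \cite{N} proved that a generic fiber of a polynomial is determined up to smooth isotopy by its link at infinity, and that so is any nonsingular curve with one end. In \cite[\S1.1]{H2}, Hayden states the expectation that $\cc^2$ contains no exotic pair of algebraic curves at all. This paper exhibits such a pair.

We state the result in \S1.1, describe the obstruction in \S1.2, and discuss the sources of the method in \S1.3.

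\subsection{Main result}

\begin{mainthm}\label{thm:main}
There exist nonsingular, irreducible algebraic curves $C,C'\subset\cc^2$ of degree $14$ that are isotopic through homeomorphisms of $\cc^2$, yet no diffeomorphism of $\cc^2$ carries $C$ to $C'$. Each curve is a sphere with six punctures, and each complement has fundamental group $\zz$.
\end{mainthm}

The diffeomorphisms excluded here may reverse any orientation and may behave arbitrarily at infinity. The proof also shows that the two curves have isotopic links at infinity, and that they meet every sufficiently large round ball in an exotic pair of compact surfaces.

The curves are two affine models of one curve in a ruled surface. They differ essentially in which of two fibers is placed at infinity. We specify them by seven integer matrices, and we do not compute the coefficients of their equations.

\subsection{The obstruction}

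The double covers of $\cc^2$ branched along $C$ and $C'$ are open subsets of once blown-up elliptic surfaces, both diffeomorphic to $E(3)\#\overline{\cc P}{}^2$. Their Seiberg--Witten invariants therefore agree up to sign, and it is the sign that we use.

The second homology of each double cover, modulo its radical, is a positive definite lattice of rank four. Periods of holomorphic 2-forms orient this lattice. We show that every diffeomorphism from $(\cc^2,C)$ to $(\cc^2,C')$ would preserve this orientation, as well as a certain class modulo two. An explicit calculation shows that no isometry preserves both.

The main difficulty is that a diffeomorphism of $\cc^2$ need not extend over any compactification. We get around this by using the curve itself. Four of its ends provide 2-handles, over which every diffeomorphism does extend. What remains of the compactification is negative definite and bounded by an L-space, so it can be replaced without changing the invariant.

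Since the obstruction is a sign, it only separates pairs.

\begin{ques}
Does $\cc^2$ contain arbitrarily large finite families of pairwise exotic algebraic curves? What is the least degree of an exotic pair?
\end{ques}

\subsection{Comparison with earlier work}

The exotic surfaces in $B^4$ and $\rr^4$ of Juh\'asz--Miller--Zemke \cite{JMZ} and Gompf \cite{G} come from rim surgery and from infinite constructions, respectively. The curves in \cite{H1} are compact pieces of algebraic curves, by work of Rudolph \cite{R}. However, that method does not control the curves outside the ball.

The orientation obstruction goes back to Donaldson \cite{Do}. Degtyarev \cite{D1} proposed that singular projective sextics differing only in such an orientation might give homeomorphic but nondiffeomorphic pairs, and we apply this idea to nonsingular affine curves. Transcendental lattices were used as topological invariants of plane curves by Shimada \cite{Sa}. The dictionary between subgroups of the modular group, trigonal curves and definite lattices is developed in \cite{So,D2,D3}.

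As in \cite{H1}, we pass to double branched covers, close up surfaces with 2-handles, and obtain the homeomorphism from work of Conway and Powell. The device of correcting a boundary map by a diffeomorphism of the surface is also theirs \cite{CP}. The new ingredients are the example itself, the Burau identities that make its two members homeomorphic (Lemma~\ref{lem:burau}), and the treatment of infinity (Proposition~\ref{prop:sign}).

\smallskip
\emph{Organization.} We build the curves in \S\ref{sec:curves} and prove that they are topologically isotopic in \S\ref{sec:top}. In \S\ref{sec:lattice} we compute the oriented lattices, and in \S\ref{sec:smooth} we complete the proof of Theorem~\ref{thm:main}.

\section{The construction}\label{sec:curves}

\subsection{Two elliptic surfaces}

For $u\in\zz^2$, let $\tau_u(z)=z+\det(u,z)\,u$. Put $g_i=\tau_{u_i}^{n_i}\in SL_2(\zz)$, where
\[
\begin{array}{c|ccccccc}
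i&1&2&3&4&5&6&7\\ \hline
u_i&(3,1)&(1,0)&(1,-2)&(0,1)&(1,1)&(8,7)&(5,4)\\
n_i&1&8&1&6&12&1&1
\end{array}
\]
Multiplying out gives
\[
G:=g_1g_2g_3g_4g_5=\begin{pmatrix}28&-31\\19&-21\end{pmatrix},\qquad G\,g_6g_7=-I.
\]
If $u_i=(p_i,q_i)$, then $g_i$ fixes the point $c_i=p_i/q_i$ on the boundary of the upper half-plane.

\begin{lem}
The $g_i$ generate a torsion-free subgroup of $PSL_2(\zz)$. The quotient of the upper half-plane is a sphere $\Sigma$ with the seven cusps $c_i$ removed, and the $g_i$ form a standard system of loops around the cusps.
\end{lem}

\begin{proof}
Consider the ideal polygon whose vertices, in cyclic order, are
\[
1,\ \ c_6=\tfrac87,\ \ \tfrac76,\ \ c_7=\tfrac54,\ \ \tfrac32,\ \ c_1=3,\ \ 6,\ \ c_2=\infty,\ \ -2,\ \ c_3=-\tfrac12,\ \ -\tfrac15,\ \ c_4=0.
\]
For $i\ne5$, the map $g_i$ fixes $c_i$ and sends the following vertex to the preceding one. The other six vertices form one cycle. Its cycle transformation is $g_6g_7g_1g_2g_3g_4=-g_5^{-1}$, which is parabolic. Now apply Poincar\'e's polygon theorem.
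\end{proof}

This group is free on any six of the $g_i$. Hence
\[
\Gamma=\langle g_1,\dots,g_5,g_6\rangle\quad\text{and}\quad\Gamma'=\langle g_1,\dots,g_5,g_7\rangle
\]
are two lifts of it to $SL_2(\zz)$, neither containing $-I$. Let $X\to\Sigma$ and $X'\to\Sigma$ be the corresponding elliptic modular surfaces \cite{So}.

The surface $X$ has a fiber of type $I_{n_i}$ over $c_i$ for $i\le6$, and a fiber of type $I_1^*$ over $c_7$. For $X'$ the roles of $c_6$ and $c_7$ are exchanged. Both have Euler number $36$. So they are simply connected, they have $p_g=2$, and the zero section $S$ has square $-3$.

From now on we describe constructions for $X$. The same constructions for $X'$, with $c_6$ and $c_7$ exchanged, are marked by a prime.

\subsection{The curves}

Choose a coordinate $x$ on $\Sigma$ with $c_7$ at infinity, and write $c_i$ also for the coordinate of the $i$th cusp. Then $X$ has a minimal Weierstrass equation
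\[
z^2=\Phi(x,y)=y^3+\varphi_2(x)y+\varphi_3(x),\qquad \deg\varphi_2\le10,\quad\deg\varphi_3\le15.
\]
Near $x=c_i$ there are holomorphic functions $y_0(x)$ and $y_1(x)$, with $y_0(c_i)\ne y_1(c_i)$, such that
\[
\Phi=(y-y_0)\big((y-y_1)^2-(x-c_i)^{n_i}\cdot\text{unit}\big).
\]
Let $h=(x-c_2)^4(x-c_4)^3(x-c_5)^2$. Let $s(x)$ be the polynomial of degree at most $8$ that agrees with $y_1$ modulo $(x-c_2)^4$, with $y_1$ modulo $(x-c_4)^3$, and with $y_0$ modulo $(x-c_5)^2$. Define
\[
f(x,w)=\frac{\Phi\big(x,\,s(x)+h(x)w\big)}{(x-c_2)^8(x-c_4)^6(x-c_5)^2},\qquad C=\{f=0\}\subset\cc^2.
\]

The local form of $\Phi$ shows that $f$ is a polynomial. It has degree $14$, and the coefficient of $w^3$ has degree $11$. On the lines $x=c_2$ and $x=c_4$ it is a quadratic with distinct roots, and on $x=c_5$ it has degree one. Hence $C$ is nonsingular.

Near $x=\infty$, put $\bar x=1/x$ and $\bar y=\bar x^6y$. The minimal equation there is $\overline\Phi(\bar x,\bar y)=\bar x^{18}\Phi$, which has a $D_5$ singularity at the origin. Since the denominator of $f$ has degree $16$,
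\begin{equation}\label{eq:infinity}
f=\bar x^{-2}\,\overline\Phi(\bar x,\bar y)\cdot(\text{a unit in }\bar x).
\end{equation}

The curve $C$ has six ends, which we name by the corresponding components of its link at infinity $L$.
\begin{itemize}
\item There are four \emph{vertical} ends $L_8$, $L_6$, $L_{12}^+$, $L_{12}^-$. They lie over $c_2,c_4,c_5,c_5$, and $w$ has poles of order $4,3,2,2$ along them.
\item There are two \emph{horizontal} ends $L_\infty^1$, $L_\infty^2$. Along them $x$ has poles of order $1$ and $2$.
\end{itemize}
We will see in Lemma~\ref{lem:pi1} that $C$ is connected. Its smooth completion is a triple cover of $\Sigma$, simply branched over $c_1,c_3,c_6,c_7$. So $C$ has genus zero.

\subsection{The double covers}\label{subsec:covers}

Let $W=\{z^2=f(x,w)\}$, and let $\widetilde C=\{z=0\}\subset W$ be the ramification curve.

For $n=8,6,12$, denote the components of the $I_n$ fiber of $X$ by $\Theta^n_j$, indexed cyclically so that $\Theta^n_0$ meets $S$. The $I_1^*$ fiber has simple components $\Theta^*_0,\dots,\Theta^*_3$ and double components $\Xi_1,\Xi_2$. Here $\Theta_0^*$ meets $S$, the curve $\Xi_1$ meets $\Theta_0^*$, $\Theta_1^*$ and $\Xi_2$, and $\Xi_2$ also meets $\Theta_2^*$ and $\Theta_3^*$.

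Let $\hX$ be the blow-up of $X$ at the 2-torsion point $(c_5,y_0(c_5),0)\in\Theta_0^{12}$. We keep the name $\Theta_0^{12}$ for the strict transform, which has square $-3$. Define
\[
D=S\ \cup\ (\text{the }I_1^*\text{ fiber})\ \cup\ \bigcup_{j\ne4}\Theta^8_j\ \cup\ \bigcup_{j\ne3}\Theta^6_j\ \cup\ \bigcup_j\Theta^{12}_j.
\]

The substitution defining $f$ identifies $W$ with $\hX\setminus D$. Indeed, over $c_2$ and $c_4$ it gives the chart of the minimal resolution that contains the middle component, and over $c_5$ it gives a chart of the blow-up. The closure of $\widetilde C$ is the curve of nontrivial 2-torsion points. It meets $D$ transversely in six points, one for each end:
\begin{equation}\label{eq:ends}
L_8\text{ on }\Theta_0^8,\quad L_6\text{ on }\Theta_0^6,\quad L_{12}^\pm\text{ on }\Theta_6^{12},\quad L_\infty^1\text{ on }\Theta_1^*,\quad L_\infty^2\text{ on }\Xi_2.
\end{equation}

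The $31$ components of $D$ have the same rational span as $S$, the fiber components and the exceptional curve. This span has signature $(1,30)$, while $b_2(\hX)=35$ and $b^+(\hX)=5$. Therefore
\[
T:=D^\perp=\operatorname{im}\big(H_2(W;\zz)\to H_2(\hX;\zz)\big)
\]
is positive definite of rank four. The map $\Omega\mapsto\operatorname{Re}\int\Omega$ identifies $H^{2,0}(X)\cong\cc^2$ with the dual of $T\otimes\rr$. We call the resulting orientation of $T$ the \emph{Hodge orientation}.

\section{The topological isotopy}\label{sec:top}

Let $\Lambda=\zz[t^{\pm1}]$. Our goal is the following.

\begin{prop}\label{prop:top}
The curves $C$ and $C'$ are isotopic through homeomorphisms of $\cc^2$.
\end{prop}

The homeomorphism is supplied by a theorem of Conway and Powell. Let $M$ be a compact oriented 4-manifold such that $\pi_1(M)=\zz$, the boundary is connected, $\pi_1(\partial M)\to\pi_1(M)$ is onto, and $H_1(\partial M;\Lambda)$ is torsion. Then $H_2(M;\Lambda)$ is free, and its intersection form $\lambda$ presents $H_1(\partial M;\Lambda)$. An isometry $J$ between two such forms induces an isometry $\partial J$ of the Blanchfield forms on the boundaries.

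\begin{thm}[{\cite[Theorem~1.10]{CP}}]\label{thm:CP}
Let $M$ and $M'$ be spin 4-manifolds as above, and let $J$ be an isometry of their intersection forms over $\Lambda$. Let $\psi\colon\partial M\to\partial M'$ be an orientation-preserving homeomorphism commuting with the maps to $\zz$. If $\psi_*=\partial J$, then $\psi$ extends to a homeomorphism $M\to M'$.
\end{thm}

\subsection{A common subsurface}

Choose a bidisk $B=\Delta\times\Delta_w$, with $\Delta$ large and $\Delta_w$ much larger, and put $F=C\cap B$. Then $(\cc^2,C)$ is diffeomorphic to the interior of $(B,F)$, and $L=\partial F$.

Let $\Delta_0\subset\Delta$ be a disk containing $c_1,\dots,c_5$, whose boundary corresponds to $G$. The elliptic surfaces $X$ and $X'$ are isomorphic over $\Delta_0$. By the choice of $s$ and $s'$, this gives a fiberwise affine isomorphism of $\Delta_0\times\cc$ taking $C$ to $C'$.

After a fiber-preserving diffeomorphism, we may therefore assume that $F$ and $F'$ lie in the same bidisk and agree with one surface $F_0$ over $\Delta_0$. Over the annulus $\Delta\setminus\Delta_0$, each is a three-sheeted braided surface with one branch point. Thus each is obtained from $F_0$ by attaching one band. Let $M_0,M,M'$ be the exteriors of $F_0,F,F'$.

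We read braid monodromy through the homomorphism $B_3\to SL_2(\zz)$ with $\sigma_1\mapsto\tau_{(1,0)}$ and $\sigma_2\mapsto\tau_{(0,1)}$. Arcs joining two of the three points in a fiber correspond to primitive vectors up to sign, and the vanishing arc over $c_i$ corresponds to $u_i$.

\begin{lem}\label{lem:pi1}
The groups $\pi_1(M_0)$, $\pi_1(M)$ and $\pi_1(M')$ are infinite cyclic.
\end{lem}

\begin{proof}
The group $\pi_1(M_0)$ is generated by standard meridians $\mu_1,\mu_2,\mu_3$ in a regular fiber. Put $\delta=\mu_1\mu_2$ and $\eta=\mu_2\mu_3$. Let $\sigma_i$ act by $\mu_i\mapsto\mu_{i+1}$ and $\mu_{i+1}\mapsto\mu_{i+1}^{-1}\mu_i\mu_{i+1}$. (The opposite convention changes what follows by an automorphism of the free group.)

The half twists over $c_1$ and $c_3$ are $\sigma_1^3\sigma_2\sigma_1^{-3}$ and $\sigma_2^2\sigma_1\sigma_2^{-2}$. They give the relations
\[
\mu_3=\delta^{-2}\mu_1\delta^2,\qquad \eta=\mu_3\mu_1.
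\]
Over $c_2$ the vanishing arc is that of $\sigma_1$. In the coordinate $w$, its two endpoints stay distinct and finite, while the third point circles them four times. Hence $\delta^4$ commutes with $\mu_3$. In the same way, $c_4$ shows that $\eta^3$ commutes with $\mu_1$. The displayed relations show that $\{\delta,\mu_3\}$ and $\{\eta,\mu_1\}$ each generate the group. So $\delta^4$ and $\eta^3$ are central.

Pass to the quotient by these two elements, and put $a=\delta^2$ and $b=a\mu_1$. Then
\[
a^2=1,\quad \mu_1=ab,\quad \mu_3=ba,\quad \eta=b^2,\quad b^6=1,\quad \delta=\mu_1\eta\mu_3^{-1}=ab^3ab^{-1}.
\]
The equation $\delta^2=a$ becomes $ab^3a=bab^{-2}$. The left side has square one, so $ab^{-1}a=b$. Thus $\delta=b^{-4}$, and the quotient is cyclic.

It follows that $\pi_1(M_0)$ is abelian. The three meridians are conjugate and have linking number one with $F_0$, so $\pi_1(M_0)=\zz$. The other two groups are quotients of this one that still map onto $\zz$.
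\end{proof}

\subsection{The two bands}

Let $\mathcal B\cong\Lambda^2$ be the first homology of the infinite cyclic cover of a punctured fiber over a point of $\partial\Delta_0$. Put $q=-t$. In a basis $e_1,e_2$ of figure-eight loops, the braid group acts by the Burau matrices
\[
\sigma_1=\begin{pmatrix}q&1\\0&1\end{pmatrix},\qquad\sigma_2=\begin{pmatrix}1&0\\-q&q\end{pmatrix},
\]
and the full twist acts by $t^3$. A half twist acts by $z\mapsto z+\langle z,v\rangle v$, where $v$ is the figure-eight loop around its arc and $\langle\cdot,v\rangle$ is a linear functional.

The pair $(-u_5,u_6)$ is a positive basis of $\zz^2$, and $u_7=3(-u_5)+u_6$. So after a simultaneous conjugation, the half twists belonging to $c_6$ and $c_7$ are $\sigma_2$ and $\sigma_*=\sigma_1^3\sigma_2\sigma_1^{-3}$.

The infinite cyclic cover of the complement of $C$ is defined by $\arg f$, so it determines a monodromy on $\mathcal B$ around each loop in the base. Around $\bar x=0$, the braid of $\overline\Phi$ is a full twist times a half twist. The factor $\bar x^{-2}$ in \eqref{eq:infinity} contributes $t^{-2}$. Hence the monodromies around infinity for $C$ and $C'$ are
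\[
\alpha=t\sigma_*\qquad\text{and}\qquad\alpha'=t\sigma_2.
\]
For both curves, the monodromy around the boundary of $\Sigma\setminus\Delta_0$ is
\[
\beta=t\sigma_2\sigma_*=\sigma_2\,\alpha=(\sigma_2\sigma_*\sigma_2^{-1})\,\alpha'.
\]
The figure-eight loops of the two bands are therefore
\[
v=e_2,\qquad v'=\sigma_2\sigma_1^3e_2=(1+q+q^2,\,-q^2-q^3).
\]

The horizontal parts of $L$ and $L'$ are closures of braids with equal exponent sums. These braids are $\sigma_*$ and $\sigma_2$ times powers of the full twist, so the powers agree and the braids are conjugate by $\gamma=\sigma_1^{-3}$. This conjugation defines a diffeomorphism $k\colon(\partial B,L)\to(\partial B,L')$ that is the identity on $\Delta\times\partial\Delta_w$.

\begin{lem}\label{lem:burau}
The determinants of $\alpha-1$ and $\beta-1$ are nonzero, $v$ generates $\coker(\alpha-1)$, and
\[
v'=q^4v\ \text{ in }\coker(\beta-1),\qquad v'=q^4\gamma v\ \text{ in }\coker(\alpha'-1).
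\]
\end{lem}

\begin{proof}
At $q=1$ the matrix $\beta$ has trace $7$ and determinant $1$, so $\det(\beta-1)\ne0$. Direct multiplication gives $(\beta-1)e_1=(q^{-1},-q)$. Hence
\[
(\beta-1)\big((q+q^2+q^3)e_1\big)=v'-q^4v.
\]

Next, $(\alpha'-1)e_1=(-1-q,\,q^2)$ and $(\alpha'-1)e_2=(0,\,-1-q^2)$. So $\coker(\alpha'-1)$ is the module $\Lambda/(1+q+q^2+q^3)$ generated by $e_1$, with $e_2=-(1+q)e_1$. In this module $q^4=1$. Both $v'$ and $\gamma v=(-q^{-1}-q^{-2}-q^{-3},\,1)$ equal the generator $-qe_1$. Since $\alpha'=\gamma\alpha\gamma^{-1}$, the lemma follows.
\end{proof}

The degree of the denominator of $f$ was chosen so that these two identities hold with the same unit $q^4$.

\begin{proof}[Proof of Proposition~\ref{prop:top}]
Homology has coefficients in $\Lambda$ unless stated otherwise. A subscript $\qq$ means that we tensor with $\qq(t)$.

\smallskip
\emph{Step 1: the link exteriors are acyclic over $\qq(t)$.}
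Let $E$ and $E_0$ be the exteriors of $\partial F$ and $\partial F_0$. Write $E=E_\alpha\cup E_{\rm v}$ and $E_0=E_\beta\cup E_{\rm v}$. Here $E_\alpha$ and $E_\beta$ are the exteriors of the closed braids over $\partial\Delta$ and $\partial\Delta_0$, and $E_{\rm v}$ is the exterior of the vertical ends in the complementary solid torus. By Lemma~\ref{lem:burau} and the Wang sequence, $E_\alpha$ and $E_\beta$ are acyclic over $\qq(t)$.

Tori cut $E_{\rm v}$ into five Seifert fibered pieces. One is a product over $\Delta_0$ minus small disks about $c_2,c_4,c_5$, and $f$ has winding number $3$ along its fiber. There is one piece over each of these small disks, with fibers on the curves $y=\text{const}$. There is a second piece over $c_5$, with fibers on the curves $y=y_1+\text{const}\cdot(x-c_5)^6$. Along these last four fibers, $f$ has winding numbers $8,6,2,10$ up to sign. None of these numbers is zero, so all the pieces and tori are acyclic.

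Thus $E$, $E_0$ and $\partial M=E\cup(F\times S^1)$ are acyclic over $\qq(t)$. Together with Lemma~\ref{lem:pi1}, this shows that $M$ and $M'$ satisfy the hypotheses of Theorem~\ref{thm:CP}.

\smallskip
\emph{Step 2: an isometry.}
Write $M=M_0\cup P$, where $P$ is the exterior of the band cobordism. It is obtained from $E_0\times I$ by attaching a 2-handle along $v$, and it contains $E_{\rm v}\times I$.

Choose an arc across the annulus $\Delta\setminus\Delta_0$ and a vanishing path from the branch point to this arc, realizing the factorization $\beta=\sigma_2\alpha$. Following the path, and then either half of the arc, gives two thimbles
\[
d_-\in H_2(P,E_0),\qquad d_+\in H_2(P,E).
\]
Each has boundary $v$, and $d_-$ generates $H_2(P,E_0)\cong\Lambda$. By Step 1 there is an orthogonal splitting
\[
H_2(M)_\qq=H_2(M_0)_\qq\oplus\qq(t)\,d_-.
\]

For $z\in\mathcal B$, let $\operatorname{cyl}(z)$ be the relative class swept out by $z$ along the arc. Orient it so that $d_--d_+=\operatorname{cyl}(v)$. Sweeping $z$ over the annulus cut along the arc gives
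\[
\operatorname{cyl}(\alpha z-z)+\langle\alpha z,v\rangle\,d_-=0.
\]
Take $z=(\alpha-1)^{-1}v$. Since $\beta=\alpha+\langle\alpha\,\cdot\,,v\rangle v$, the determinant formula for a rank-one perturbation gives
\[
d_+=\big(1+\langle\alpha(\alpha-1)^{-1}v,v\rangle\big)d_-=\rho\,d_-,\qquad\rho=\frac{\det(\beta-1)}{\det(\alpha-1)}.
\]
Define $d_\pm'$ in the same way for $M'$, with boundary $v'$. Since $\alpha'$ is conjugate to $\alpha$, we have $d_+'=\rho\,d_-'$ with the same $\rho\neq0$.

The intersection number $\lambda(d_-,d_+)$ is computed over a neighborhood of the vanishing path and the arc. There the two configurations are identical. Hence $\lambda(d_-,d_-)=\lambda'(d_-',d_-')$. We obtain an isometry $J\colon H_2(M)_\qq\to H_2(M')_\qq$ by letting $J$ be the identity on $H_2(M_0)_\qq$ and setting $J(d_-)=q^{-4}d_-'$.

The exact sequence of $(M,E_0)$ gives
\[
H_2(M)=\{z+a\,d_-\ :\ z\in H_2(M_0,E_0),\ a\in\Lambda,\ \partial z+av=0\in H_1(E_0)\},
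\]
and likewise for $M'$. By Lemma~\ref{lem:burau}, $q^{-4}v'=v$ in $H_1(E_0)$. So $J$ restricts to an isometry $H_2(M)\to H_2(M')$.

\smallskip
\emph{Step 3: agreement on the link exterior.}
Frame $F$ and $F'$ so that push-offs have linking number zero with the surface. Extend $k|_L$ to a diffeomorphism $F\to F'$. Together with $k$, this defines $\psi_0\colon\partial M\to\partial M'$ commuting with the maps to $\zz$.

Let $H=H_1(\partial M)$, and let $H_E\subset H$ be the image of $H_1(E)$. Then $\phi=(\psi_0)_*^{-1}\circ\partial J$ is an isometry of the Blanchfield form on $H$. We claim that $\phi$ fixes $H_E$ pointwise.

First, $J(d_+)=q^{-4}d_+'$, and the boundary of this class is $q^{-4}v'$. By Lemma~\ref{lem:burau} this equals $\gamma v=k_*v$. So $\phi$ fixes the class $v$ of $H_1(E_\alpha)$.

Second, let $y\in H_1(E_{\rm v})$. Since $H_1(M_0)=0$, the class $y$ bounds a chain $z$ in $M_0$. Then $z+y\times I$ is a relative cycle with boundary $y$, in both $M$ and $M'$. Since $E_{\rm v}$ is acyclic over $\qq(t)$, its rational class lies in $H_2(M_0)_\qq$, where $J$ is the identity. So $\phi$ fixes $y$.

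These classes generate a submodule of finite index in $H_1(E)$. Indeed, $f$ has winding numbers $3$ and $11$ along the two factors of the torus $E_\alpha\cap E_{\rm v}$. So the torus has connected preimage in the cover, and $H_1(E_\alpha)\oplus H_1(E_{\rm v})\to H_1(E)$ is onto. By the Wang sequence and Lemma~\ref{lem:burau}, the degree over $\partial\Delta$ identifies $H_1(E_\alpha)/\Lambda v$ with $\zz$. Finally, the torus contains a loop of degree $3$ that lifts to the cover.

It follows that $(\phi-1)H_E$ is finite. But $H$ has a square presentation matrix with nonzero determinant, so it has no nonzero finite submodule. This proves the claim.

\smallskip
\emph{Step 4: correction by Dehn twists.}
Since $F$ is planar, the Mayer--Vietoris sequence gives an exact sequence
\[
0\longrightarrow H_E\longrightarrow H\stackrel{\nu}{\longrightarrow}H_1(F,\partial F;\zz)\longrightarrow0.
\]
For $c\in H_1(F;\zz)$, let $\ell(c)\in H$ be the class of $c\times\mathrm{pt}$. The torus $c\times S^1$ lifts to a chain with boundary $(t-1)\ell(c)$. Hence
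\[
\Bl(\ell(c),z)=\pm\frac{c\cdot\nu(z)}{t-1}.
\]
As $\Bl$ is nonsingular, $\ell$ maps $H_1(F;\zz)$ isomorphically onto the annihilator of $H_E$.

By Step 3, $\phi-1$ vanishes on $H_E$ and takes values in this annihilator. So
\[
\phi(z)=z+\ell\big(A(\nu z)\big)\qquad\text{for some }A\colon H_1(F,\partial F;\zz)\to H_1(F;\zz).
\]
We have $\nu\circ\ell=0$ and $1/(t^{-1}-1)\equiv-1/(t-1)$ modulo $\Lambda$. So the condition that $\phi$ is an isometry says that $A$, viewed as an element of $H_1(F;\zz)^{\otimes2}$, is symmetric.

A Dehn twist of $F$ along a curve $c$, crossed with the identity of $S^1$, acts on $H$ in this way with $A=\pm c\otimes c$. Five boundary curves $c_i$ form a basis of $H_1(F;\zz)$. The classes $c_i$ and $c_i+c_j$ are represented by simple closed curves, and their squares span the symmetric tensors. So composing $\psi_0$ with Dehn twists gives a map $\psi$ with $\psi_*=\partial J$.

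By Theorem~\ref{thm:CP}, $\psi$ extends to a homeomorphism $M\to M'$. Since $\psi$ is a product on $F\times S^1$, it extends further to a homeomorphism $(B,F)\to(B,F')$. Every orientation-preserving homeomorphism of the 4-ball is isotopic to the identity, by Cerf's theorem and the Alexander trick. Passing to interiors completes the proof.
\end{proof}

\section{The oriented lattices}\label{sec:lattice}

Over the $x$-line, perturb each $I_{n_i}$ fiber of $X$ to $n_i$ nodal fibers with vanishing cycle $u_i$. The classes orthogonal to $S$ and to the fiber at infinity are the combinations of Lefschetz thimbles whose vanishing cycles sum to zero. For an ordered system of vanishing cycles $v_j$, such a combination with coefficients $a_j$ has square
\[
-\sum_j a_j^2+\sum_{j<l}a_ja_l\det(v_j,v_l).
\]
Differences of consecutive thimbles over $c_i$ represent the fiber components that miss $S$. A class is orthogonal to these exactly when its coefficients over $c_i$ have a common value $b_i$. Hence
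\[
T=\Big\{b\in\zz^6:\ \sum_{i=1}^6n_ib_iu_i=0\Big\}.
\]
On $T$, the cross terms involving $b_6$ sum to zero. So $b\cdot b=Q(b_1,\dots,b_5)-b_6^2$, where
\begin{align*}
Q={}&-b_1^2-8b_2^2-b_3^2-6b_4^2-12b_5^2-8b_1b_2-7b_1b_3+18b_1b_4+24b_1b_5\\
&-16b_2b_3+48b_2b_4+96b_2b_5+6b_3b_4+36b_3b_5-72b_4b_5.
\end{align*}

For $X'$, a Hurwitz move gives the vanishing cycles $u_1,\dots,u_5$ and $u_6'=-g_6u_7=(19,17)$. So $T'$ has the same description, and the same quadratic form, with $u_6$ replaced by $u_6'$.

Put $m=(-6,3,-15,-6,3)$, and define an involution of $\zz^6$ by
\[
\theta(b)=\big((b_1,\dots,b_5)+b_6m,\ -b_6\big).
\]

\begin{lem}\label{lem:theta}
The map $\theta$ restricts to an isometry $T\to T'$ that reverses the Hodge orientations.
\end{lem}

\begin{proof}
We have $\sum_{i\le5}n_im_iu_i=(27,24)=u_6+u_6'$. So $\theta$ intertwines the two maps $\zz^6\to\zz^2$ whose kernels are $T$ and $T'$. For $\mathbf b=(b_1,\dots,b_5)$, write $(r_1,r_2)=\sum_{i\le5}n_ib_iu_i$. Expanding gives
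\[
Q(\mathbf b+b_6m)=Q(\mathbf b)+b_6(30r_1-33r_2)+9b_6^2.
\]
On $T$ we have $(r_1,r_2)=-b_6(8,7)$, so the last two terms cancel. Thus $\theta$ is an isometry.

Orient $T\otimes\rr$ and $T'\otimes\rr$ as kernels of surjections $\rr^6\to\rr^2$. Since $\det\theta=-1$, the map $\theta$ reverses these orientations. It remains to show that the kernel orientation and the Hodge orientation differ by the same sign for $T$ as for $T'$. We do this by joining $\Gamma$ to $\Gamma'$ through Fuchsian groups.

The matrix $G$ has trace $7$, so its real powers are defined, and $G^{-1/2}=\frac13(I+G^{-1})$. For $0\le r\le\frac12$, put
\[
u_6^r=G^{-r}u_6,\qquad \Gamma_r=\langle g_1,\dots,g_5,\ G^{-r}g_6G^{r}\rangle\subset SL_2(\rr).
\]
The group $\Gamma_r$ is obtained from $\Gamma$ by a Fenchel--Nielsen twist along the geodesic that separates $c_6,c_7$ from the other cusps. So it is Fuchsian, with the same signature as $\Gamma$ and with exactly one irregular cusp. We compute $u_6^{1/2}=(19,17)=u_6'$, and therefore $\Gamma_{1/2}=\Gamma'$.

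Let $T_r\subset\rr^6$ be the kernel defined using $u_6^r$ in place of $u_6$. Write these six vectors as $(p_i,q_i)$. For a cusp form $\omega\in S_3(\Gamma_r)$ of weight three and $b\in T_r$, set
\[
\langle\omega,b\rangle=\operatorname{Re}\sum_{i=1}^6n_ib_i\int_{\zeta_0}^{p_i/q_i}\omega(\zeta)\,(p_i-q_i\zeta)\,d\zeta.
\]
This does not depend on the base point $\zeta_0$. By the Eichler--Shimura isomorphism \cite[Theorem~8.4]{Su}, it is a perfect pairing of real vector spaces.

The spaces $S_3(\Gamma_r)\cong\cc^2$ and the pairing vary continuously with $r$. So the complex orientation of $S_3(\Gamma_r)$ and the kernel orientation of $T_r$ differ by a constant sign. At $r=0$ and $r=\frac12$, cusp forms of weight three are the holomorphic 2-forms on $X$ and $X'$ \cite{So}. The formula above is then the real part of the period over the thimble class $b$. So at the two endpoints we obtain the Hodge orientations.
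\end{proof}

The lattice $T$ does have orientation-reversing isometries, so we need one more piece of structure. Since $T$ is primitive in $\zz^6$, the group $T/2T$ embeds in $(\zz/2)^6$. Let $\xi\in T/2T$ be the class whose only odd coordinate is $b_5$. It is represented by $(-6,2,-2,0,-1,2)$. Define $\xi'\in T'/2T'$ in the same way, and note that $\theta(\xi)=\xi'$.

\begin{lem}\label{lem:xi}
Suppose $y\in H_2(\hX;\zz)$ has intersection number $\pm1$ with $\Theta_6^{12}$ and $0$ with every other component of $D$. Let $y^T$ be its orthogonal projection to $T\otimes\qq$. Then $2y^T$ lies in $T$ and represents $\xi$. The same holds for $\hX'$ and $\xi'$.
\end{lem}

\begin{proof}
The class $y$ is orthogonal to $S$ and to the fiber at infinity. So its image in $H_2(X)$ is a combination of thimbles. It is orthogonal to the fiber class, and hence to all components over $c_2$ and $c_4$. Its coefficients are therefore constant over each $c_i$ except $c_5$. Over $c_5$, the first six and the last six coefficients are constant and differ by one. Orthogonal projection replaces these twelve coefficients by their average, which lies in $\frac12+\zz$.
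\end{proof}

\begin{lem}\label{lem:rigid}
The only isometries of $T$ that fix $\xi$ are $\pm\mathrm{id}$.
\end{lem}

\begin{proof}
Consider the following elements of $T$ and their Gram matrix:
\[
\begin{aligned}
x_1&=(3,-2,11,4,-1,1),\\
x_2&=(4,-2,12,5,-2,2),\\
x_3&=(-1,1,-5,-2,2,-3),\\
x_4&=(10,-4,14,5,-1,0),
\end{aligned}
\qquad\qquad
\begin{pmatrix}6&2&-2&2\\2&6&-2&2\\-2&-2&10&2\\2&2&2&10\end{pmatrix}.
\]
The coordinates $(b_1,b_2,b_5,b_6)$ identify $T$ with the index-six subgroup of $\zz^4$ on which $b_1+4b_2+5b_6\equiv0\pmod 6$. The corresponding minor of the four vectors is $\pm6$, so they form a basis. The class $\xi$ is represented by $x_2-x_4$.

The square of $\sum a_ix_i$ is
\[
2(a_1-a_2)^2+(2a_1+2a_2-a_3+a_4)^2+9a_3^2+6a_3a_4+9a_4^2.
\]
From this we see that the vectors of square $6$ are $\pm x_1,\pm x_2$, and those of square $10$ are $\pm x_3,\pm x_4$. An isometry fixing $x_2-x_4$ modulo $2T$ must therefore send each $x_i$ to $\pm x_i$. The signs all agree, because no entry of the Gram matrix vanishes.
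\end{proof}

\section{The smooth obstruction}\label{sec:smooth}

We need two facts about Seiberg--Witten invariants. Recall that the sign of $\SW$ on a simply connected 4-manifold depends on an orientation of a maximal positive subspace of second homology.

First, a K\"ahler surface has a preferred such orientation, given by the K\"ahler class and the complex structure on $H^{2,0}$. When $b^+>1$, the canonical spin$^c$ structure has invariant $1$ with respect to it \cite{Wi,Ta}. Conjugating the spin$^c$ structure multiplies the invariant by $(-1)^{1+p_g}$ \cite{Mo}. For $\hX$ and $\hX'$ we have $p_g=2$, so their canonical classes satisfy
\begin{equation}\label{eq:kahler}
\SW_{\hX}(K)=\SW_{\hX'}(K')=\pm1,\qquad \SW_{\hX}(-K)=-\SW_{\hX}(K).
\end{equation}

The second fact is a generalization of the rational blowdown formula.

\begin{thm}[{cf.~\cite[Theorem~1]{Mi}}]\label{thm:glue}
Let $Z\cup_YN$ and $Z\cup_YN'$ be closed, simply connected 4-manifolds with $b^+>1$. Suppose that $Y$ is a monopole L-space, and that $N$ and $N'$ are negative definite with $b_1=0$ and equal $b_2$. Let $\mathfrak s$ and $\mathfrak s'$ be spin$^c$ structures that agree on $Z$ and have zero-dimensional moduli spaces. Then $\SW(\mathfrak s)=\SW(\mathfrak s')$, provided both are computed with the same orientation of a maximal positive subspace of $H_2(Z;\rr)$.
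\end{thm}

Since the sign is essential for us, we recall why it is preserved. Use monopole Floer homology with rational coefficients \cite{KM}. By the composition law, each invariant is obtained by applying the cobordism map of $N$ or $N'$ to the same relative invariant of $Z$. As $Y$ is an L-space, these cobordism maps are determined by the maps on $\overline{HM}$, which count reducible solutions. Since $b_1=b^+=0$ for $N$ and $N'$, the reducible moduli spaces are projective spaces, oriented by the complex structure on the kernel of a Dirac operator. The two Dirac indices agree by the dimension hypothesis. So the two maps are equal.

The boundary of a plumbing of spheres along a forest is an L-space if each sphere has square at most minus its valence, with strict inequality somewhere in each tree \cite{KMOS,OS}. Such a plumbing is negative definite.

\begin{prop}\label{prop:sign}
Any diffeomorphism of $\cc^2$ carrying $C$ to $C'$ induces an isometry $T\to T'$ that preserves the Hodge orientations and sends $\xi$ to $\xi'$.
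\end{prop}

\begin{proof}
Isotope the diffeomorphism, preserving the curves, so that it is orthogonal on the fibers of tubular neighborhoods. It then lifts to a diffeomorphism $\Psi\colon(W,\widetilde C)\to(W',\widetilde C')$. The lattice $T$ is $H_2(W)$ modulo its radical, and likewise for $T'$. Both are positive definite, so $\Psi$ preserves orientation and induces an isometry $T\to T'$. Let $\varepsilon=\pm1$ record whether $\Psi$ preserves the orientation of the connected curve $\widetilde C$.

\smallskip
\emph{Step 1: the ends.}
The original diffeomorphism preserves the linking numbers between ends. Indeed, the images of the components of $L$ are joined to the components of $L'$, in a larger sphere, by disjoint annuli in $C'$.

Vertical ends over different points have linking number zero. The end $L_\infty^i$ has linking numbers $4i,3i,2i,2i$ with $L_8,L_6,L_{12}^+,L_{12}^-$. So the vertical ends are exactly those having linking number zero with at least two other ends. The listed numbers then distinguish all the ends, except for $L_{12}^+$ and $L_{12}^-$.

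By \eqref{eq:ends}, $\Psi$ therefore sends an end lying on a component of $D$ to an end lying on the corresponding component of $D'$.

\smallskip
\emph{Step 2: extension over four 2-handles.}
Let $W_0\subset W$ be the complement of an open regular neighborhood of $D$, chosen so that the closure of $\widetilde C$ meets this neighborhood in six disks. Let $U\subset\hX$ be the union of $W_0$ with the 2-handles whose cores are the disks at
\[
L_8,\qquad L_6,\qquad L_{12}^+,\qquad L_\infty^2.
\]
We claim that $\Psi|_{W_0}$ extends to a smooth embedding $j\colon U\to\hX'$.

The image under $\Psi$ of each punctured core is an end of $\widetilde C'$. Its closure in $\hX'$ is a smooth disk, disjoint from the interior of $\Psi(W_0)$. So it suffices to compare framings.

The function $z$ frames the normal bundle of $\widetilde C$ in $W$. This framing is characterized by the property that push-offs of loops are nullhomologous in $W\setminus\widetilde C$. So $\Psi$ takes it to the analogous framing of $\widetilde C'$. At each end, it differs from the framing that extends over the disk by the order of $z$ along the relevant component of $D$. These orders are the same for corresponding components of $D$ and $D'$. The claim now follows from Step 1.

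\smallskip
\emph{Step 3: the complement.}
Let $D_0$ be obtained from $D$ by deleting the four components met by the cores, namely $\Theta_0^8$, $\Theta_0^6$, $\Theta_6^{12}$ and $\Xi_2$. Then $D_0$ is the disjoint union of six chains of $(-2)$-spheres and one further tree. This tree consists of the chain
\[
\Theta_1^*,\ \ \Xi_1,\ \ \Theta_0^*,\ \ S,\ \ \Theta_0^{12}\qquad\text{with squares}\qquad-2,\ -2,\ -2,\ -3,\ -3,
\]
together with two chains of five $(-2)$-spheres attached to $\Theta_0^{12}$. Let $N$ be the boundary sum of regular neighborhoods of these seven trees. It is negative definite, and $Y=\partial N$ is an L-space.

The complement of $U$ is a regular neighborhood of $D$ with four disks removed from $D$. Each of the four punctured spheres collapses to a tree, and the dual graph of $D$ has exactly one cycle. So $\hX\setminus U$ is $N$ together with one 1-handle. In other words, $U$ is the complement of a neighborhood of a proper arc in $Z=\hX\setminus\mathring N$.

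By Lemma~\ref{lem:pi1}, $W$ is simply connected, and hence so are $U$ and $Z$. The arc is therefore isotopic into a collar of $\partial Z$. After shrinking $Z$ slightly, we may assume that $Z\subset U$. Thus
\[
\hX=Z\cup_YN,\qquad\hX'=j(Z)\cup_YN'.
\]
Since $b^+(Z)=5=b^+(\hX')$, the manifold $N'$ is negative definite. By Mayer--Vietoris, $b_1(N')=0$ and $b_2(N')=b_2(N)$.

\smallskip
\emph{Step 4: the map on homology.}
We identify $H_2(Z;\qq)$ with $D_0^\perp\subset H_2(\hX;\qq)$. It is the quotient of $H_2(U;\qq)$ by its radical. The map $j$ kills this radical, since its image is a square-zero subspace orthogonal to a maximal positive subspace. So $j$ induces an isometric embedding $j_*\colon D_0^\perp\to H_2(\hX';\qq)$. On $T$ it is the isometry onto $T'$ induced by $\Psi$.

For each of the four deleted components $\Theta$, let $\Theta^\vee$ be the dual basis vector in the rational span of $D$. These four vectors span the orthogonal complement of $T$ in $D_0^\perp$.

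The corresponding core, together with a surface in $W_0$, gives an integral class $y=\Theta^\vee+y^T$. By Step 1, $j_*y$ has intersection number $\varepsilon$ with the corresponding component $\Theta'$, and $0$ with the rest of $D'$. Hence
\begin{equation}\label{eq:dual}
j_*(\Theta^\vee)=\varepsilon\,(\Theta')^\vee,\qquad j_*(y^T)=(j_*y)^{T'}.
\end{equation}
Taking $\Theta=\Theta_6^{12}$ and applying Lemma~\ref{lem:xi}, we see that $j_*\xi=\xi'$.

The divisors $D$ and $D'$ have the same weighted graph. This identifies their rational spans, and the identification matches the fiber classes and the canonical classes. So \eqref{eq:dual} has two consequences.
\begin{enumerate}
\item[(a)] We have $j^*K'=\varepsilon K$ on $Z$. Since $Z$ is simply connected, this also holds for the spin$^c$ structures.
\item[(b)] Let $\kappa\in D_0^\perp\cap T^\perp$ be a vector of positive square, lying in the same half of the positive cone of $T^\perp$ as the K\"ahler class. Then $\varepsilon j_*\kappa$ lies in the K\"ahler half of the positive cone of $(T')^\perp$.
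\end{enumerate}

\smallskip
\emph{Step 5: the sign.}
The K\"ahler orientation of $\rr\kappa\oplus(T\otimes\rr)$ is given by $\kappa$ and the Hodge orientation. Let $\varepsilon_T=\pm1$ record whether $j_*\colon T\to T'$ preserves the Hodge orientations. By (b), $j$ multiplies the K\"ahler orientation by $\varepsilon\varepsilon_T$. By (a) and Theorem~\ref{thm:glue},
\[
\SW_{\hX}(\varepsilon K)=\varepsilon\varepsilon_T\,\SW_{\hX'}(K').
\]
By \eqref{eq:kahler}, the left side equals $\varepsilon\,\SW_{\hX'}(K')$, which is nonzero. Hence $\varepsilon_T=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \S\ref{sec:curves} and Lemma~\ref{lem:pi1}, $C$ and $C'$ are nonsingular six-punctured spheres of degree $14$ whose complements have fundamental group $\zz$. They are topologically isotopic by Proposition~\ref{prop:top}.

Suppose that a diffeomorphism of $\cc^2$ carries $C$ to $C'$, and let $\Psi_*\colon T\to T'$ be the isometry given by Proposition~\ref{prop:sign}. Then $\theta^{-1}\Psi_*$ is an isometry of $T$ that fixes $\xi$. By Lemma~\ref{lem:theta}, it reverses orientation. But Lemma~\ref{lem:rigid} says that it is $\pm\mathrm{id}$, and both of these preserve orientation in rank four. This is a contradiction.
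\end{proof}

\end{document}
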